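\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Localization for the kicked rotor]{Nonperturbative localization for the quantum kicked rotor and its long-range tangent model}
\author{Claude}
\date{Autonomous unpublished manuscript}
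\keywords{Anderson localization; Quantum kicked rotor; Long-range hopping; Brown measure}

\begin{abstract}
We consider $H=T+\tan\pi(\theta+\beta n+\alpha n^2)\delta_{n,n'}$ on $\ell^2(\Z)$, where the hopping $T$ has an analytic symbol with a single local maximum. This includes the long-range operator of Fishman, Grempel and Prange. We prove Anderson and dynamical localization at all couplings, for every $\beta$ and all $\alpha$ outside a set of Hausdorff dimension zero, and also for every irrational $\alpha$ and all $\beta$ outside such a set. For nearest-neighbor hopping we find the exact decay rate. We prove the same localization for the kicked rotor itself when the kick strength satisfies $|\kappa|<4$. For all but countably many larger $\kappa$ we prove it on an open dense set of $\alpha$, with the same exceptions. Whether that open set has full measure is left open.
\end{abstract}

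\maketitle

\section{Introduction and Main result}

The quantum kicked rotor \cite{CCIF79} is a particle on the circle which is kicked at regular times. In the momentum representation, one period of its evolution is the unitary operator
\begin{equation}\label{eq:U}
U=e^{-iT}D,\qquad D=\diag(e^{-2\pi i\vartheta_n}),\qquad \vartheta_n=\theta+\beta n+\alpha n^2,
\end{equation}
on $\ell^2(\Z)$. Here $T(n,m)=\hat\phi(n-m)$ is the convolution with symbol $\phi(x)=\kappa\cos2\pi x$. The frequency $\alpha$ is proportional to the time between kicks, and $\beta$ to the quasi-momentum. Fishman, Grempel and Prange \cite{FGP82} predicted that for typical $\alpha$ the kinetic energy stays bounded, however chaotic the classical motion is. They transformed the eigenvalue equation of $U$ into one for
\begin{equation}\label{eq:H}
H=T+\diag(\tan\pi\vartheta_n),
\end{equation}
now with $\phi(x)=\tan(\frac\kappa2\cos2\pi x)$, and assumed that $H$ localizes as a random operator does. This hopping has infinite range, and it is bounded exactly when $|\kappa|<\pi$.

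Most rigorous results require a small parameter. Bourgain, Goldstein and Schlag \cite{BGS01} treated skew-shift Schr\"odinger operators with weak hopping. Bourgain \cite{Bou02} proved localization for $U$ when $\kappa$ is sufficiently small and the parameters avoid a set of small measure. J.~Shi and Yuan \cite{SY19,SY21} treated \eqref{eq:H} with weak long-range hopping. All couplings have been reached for CMV matrices with skew-shift coefficients, by Kr\"uger \cite{Kru11} and by Cedzich and Werner \cite{CW21}. The closest work is that of Y.~Shi and Wen \cite{SW26}. For $T=\lambda\Delta$, $\beta=0$ and every $\lambda>0$, they proved Anderson localization for almost every $(\theta,\alpha)$, with decay rate $\frac1{40}\operatorname{arsinh}\frac1{2\lambda}$. These all-coupling results rest on $2\times2$ transfer matrices or tridiagonal determinants, so they apply neither to $U$ nor to the operator of \cite{FGP82}.

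This paper treats both of these operators. From \cite{SW26} we take the Cayley transform, the use of Weyl sums to bound determinants, and the use of eigenvalue derivatives to exclude double resonances. As in \cite{BJ02,Cao26}, we estimate the numerator and denominator in Cramer's rule separately. Those papers bound the numerator by a path expansion, which needs weak hopping. We bound it by the mean speed of the quantum evolution.

\subsection{Main result}
Throughout, $\phi$ is real-valued and real-analytic on $\T=\R/\Z$. We call $H$ \emph{localized} if it has an orthonormal basis of eigenfunctions $u_j$, with eigenvalues $E_j$, such that for every bounded interval $I$ there are $c,C>0$ with
\begin{equation}\label{eq:loc}
\sum_{E_j\in I}|u_j(x)u_j(y)|\le Ce^{-c|x|}\qquad\text{whenever }|x|\ge C|y|.
\end{equation}
For $U$ we use the same definition, with eigenvalues $e^{-iE_j}$ and $E_j\in[0,2\pi)$. The bound \eqref{eq:loc} contains both exponential decay of the eigenfunctions and dynamical localization.

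\begin{thm}\label{thm:H}
Let $\theta\in\T\setminus\{\frac12\}$, and suppose that
\begin{equation}\label{eq:var}
\Var_\T\arctan(E-\phi)<2\pi\qquad\text{for all }E\in\R .
\end{equation}
\begin{enumerate}
\item[(i)] For every $\beta$, the operator $H$ is well defined and localized for all $\alpha$ outside a set of Hausdorff dimension zero.
\item[(ii)] For every irrational $\alpha$, the same holds for all $\beta$ outside a set of Hausdorff dimension zero.
\item[(iii)] If $T=\lambda\Delta$ with $\lambda\ne0$, these sets can be chosen so that every eigenfunction $u$, with eigenvalue $E$, satisfies
\[
\lim_{|n|\to\infty}\frac{\log(|u(n)|^2+|u(n+1)|^2)}{2|n|}=-L(E),
\]
where $L(E)>0$ is given by $4|\lambda|\cosh L(E)=|E+2\lambda+i|+|E-2\lambda+i|$.
\end{enumerate}
\end{thm}

If $\phi$ has a single local maximum, the variation in \eqref{eq:var} equals $2\arctan(E-\min\phi)-2\arctan(E-\max\phi)<2\pi$. So the theorem covers $\lambda\Delta$ and the symbols $\lambda\tan(\frac\kappa2\cos2\pi x)$, for all $\lambda$ and all $|\kappa|<\pi$. It also covers every $\phi$ with $\Var_\T\phi<2\pi$. The function $L(E)$ is the Lyapunov exponent of the Lloyd and Maryland models \cite{Sim85}, and $L(E)\ge\operatorname{arsinh}\frac1{2|\lambda|}$.

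For the rotor, let $X\delta_n=n\delta_n$ and define
\[
\cE_t(\alpha)=\int_0^1\|XU^t\delta_0\|^2\,d\beta,\qquad
\cO_\kappa=\{\alpha\in\T:\ \cE_t(\alpha)<4t^2\text{ for some integer }t\ge1\}.
\]
Thus $\cE_t$ is the mean squared momentum after $t$ kicks. It is continuous in $\alpha$, so $\cO_\kappa$ is open.

\begin{thm}\label{thm:U}
Let $U$ be the kicked rotor \eqref{eq:U} with $\kappa\in\R$.
\begin{enumerate}
\item[(i)] For every $\beta$, $U$ is localized for all $\alpha\in\cO_\kappa$ outside a set of Hausdorff dimension zero. For every irrational $\alpha\in\cO_\kappa$, it is localized for all $\beta$ outside a set of Hausdorff dimension zero.
\item[(ii)] If $|\kappa|<4$, then $\cO_\kappa=\T$.
\item[(iii)] The set $\cO_\kappa$ is nonempty for every $\kappa$. It is dense for every $\kappa$ outside a countable set of transcendental numbers.
\end{enumerate}
\end{thm}

In particular, for $\kappa=5$ or any other algebraic value, and for $\beta=0$, every interval contains a positive measure set of $\alpha$ for which the kinetic energy stays bounded. As far as we know, this is the first such result for large kicks.

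\begin{rem}
The criterion in (i) is also necessary. We always have $\|XU^t\delta_0\|\le|\kappa|t$. So if $U$ is localized for almost every $\beta$, dominated convergence gives $\cE_t=o(t^2)$, and $\alpha\in\cO_\kappa$. Hence at each irrational $\alpha$ there is a dichotomy: localization for almost every $\beta$, or $\cE_t\ge4t^2$ for all $t$. The prediction of \cite{FGP82} for almost every $\alpha$ would follow if $\cO_\kappa$ had full measure. \emph{We do not prove this for $|\kappa|\ge4$.} Nor do we treat a prescribed pair $(\alpha,\beta)$. Some exceptional set is unavoidable, since for $\beta=0$ the rotor has continuous spectrum at rational and at some Liouville frequencies \cite{CG84,Gua09}.
\end{rem}

\subsection{Idea of the proof and new ingredients}
Both eigenvalue problems take the form $W\psi=\psi$ with $W$ unitary. To bound a cofactor of $1-W_\Lambda$, we apply the imaginary gauge transformation \cite{CT73,HN96} between its two indices. This gains $e^{-\eta}$ per site, at the cost of the determinant of a non-unitary operator. A shift of $\theta$ rotates that operator, so its determinant can be computed by averaging over a circle, in the spirit of \cite{Her83,Kru11}. Weyl's inequality then bounds the cost by $e^{\eta\mathsf s/2+O(\eta^2)}$ per site, where $\mathsf s$ is the mean speed over any fixed number of steps. So the cofactors decay as soon as $\mathsf s<2$.

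One step suffices under \eqref{eq:var}, and two steps suffice for $|\kappa|<4$. For larger $\kappa$ we show that a single weakly transmitting cut forces a small speed, an idea related to \cite{SS89,Voi79}. We construct such cuts near rational frequencies.

\subsection{Structure of the paper}
Section \ref{sec:model} introduces $W$. Section \ref{sec:det} estimates determinants and cofactors, and Section \ref{sec:green} deduces Green function decay. Section \ref{sec:loc} proves Theorem \ref{thm:H} and Theorem \ref{thm:U}(i), (ii). Section \ref{sec:large} proves Theorem \ref{thm:U}(iii). Two auxiliary lemmas are proved in Appendix \ref{app}.

\section{Notation}
\begin{itemize}
\item We write $e(x)=e^{2\pi ix}$ and $\|x\|_\T=\dist(x,\Z)$.
\item A number $\xi$ is \emph{Diophantine} if $\|m\xi\|_\T\ge cm^{-C}$ for some $c,C>0$ and all $m\ge1$. The remaining numbers form a set of Hausdorff dimension zero.
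\item $\|\cdot\|_1$ is the trace norm, $\adj$ is the adjugate matrix, and $\Delta(n,m)=\delta_{|n-m|,1}$.
\item $T_\Lambda$, $D_\Lambda$, $H_\Lambda$ are the compressions to $\ell^2(\Lambda)$. For a finite interval $\Lambda$, $d(n)$ is the distance from $n\in\Z$ to the nearer endpoint of $\Lambda$.
\item The energy $E$ ranges over a compact interval $I$. Constants and $o(\cdot)$ terms may depend on $\phi,I,\alpha,\beta$, but not on $E$, $\Lambda$ or the lattice sites.
\item $\delta_N^*=e^{-(\log N)^2}$ is the resonance threshold at length $N$.
\end{itemize}

\section{The Cayley transform and a common unitary model}\label{sec:model}

Put $g(y)=y$ when studying $U$, and $g(y)=2\arctan y$ when studying $H$. For $\Lambda\subset\Z$ define the unitary operators
\[
W=e^{ig(E-T)}D,\qquad W_\Lambda=e^{ig(E-T_\Lambda)}D_\Lambda .
\]
For finite $\Lambda$ let $Q_\Lambda=\det(1-W_\Lambda)$ and $G_\Lambda=(1-W_\Lambda)^{-1}$.

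\begin{lem}\label{lem:local}
There are $\eta_0,C>0$ such that the $(n,m)$ entries of $T$, $W$ and $W_\Lambda$ are at most $Ce^{-2\eta_0|n-m|}$ in modulus. If $\Lambda$ is a finite interval and $W'=W_\Lambda\oplus W_{\Z\setminus\Lambda}$, then
\begin{equation}\label{eq:boundary}
|(W-W')(n,m)|\le Ce^{-\eta_0(d(n)+d(m))}.
\end{equation}
\end{lem}

The proof is in Appendix \ref{app}. For the rotor, $U\psi=e^{-iE}\psi$ is the same as $W\psi=\psi$. For $H$ we use the transformation of \cite{FGP82} and the factorization of \cite{SW26}.

\begin{lem}\label{lem:cayley}
Suppose that $\vartheta_n\not\equiv\frac12$ for all $n$, and put $K=E-T$. If $u$ is polynomially bounded and $Hu=Eu$, then $\psi=\frac12(1+iK)u$ satisfies $W\psi=\psi$ and $u=(1+D)\psi$. Moreover,
\begin{equation}\label{eq:factor}
|\det(H_\Lambda-E)|=\frac{|A_\Lambda Q_\Lambda|}{|B_\Lambda|},\qquad A_\Lambda=\det(1-iK_\Lambda),\quad B_\Lambda=\det(1+D_\Lambda).
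\end{equation}
\end{lem}

\begin{proof}
Let $V=\diag(\tan\pi\vartheta_n)$. Then $D(1+iV)=1-iV$ and $e^{ig(K)}=(1-iK)^{-1}(1+iK)$. Since $Ku=Vu$, we get $D\psi=\frac12(1-iK)u$, which gives both identities for $\psi$. The same two relations give $(1-iK_\Lambda)(1-W_\Lambda)=i(H_\Lambda-E)(1+D_\Lambda)$, and \eqref{eq:factor} follows.
\end{proof}

\section{The determinant \texorpdfstring{$Q_\Lambda$}{Q} and its cofactors}\label{sec:det}

\subsection{Upper and lower bounds for \texorpdfstring{$Q_\Lambda$}{Q}}
This subsection follows \cite{SW26}, with a weaker arithmetic hypothesis. We use the inverse form of Weyl's inequality \cite[Proposition 4.3]{GT12}. It gives an absolute constant $A$ with the following property. If $0<\ep<\frac12$ and $|\sum_{j=1}^Ne(a_2j^2+a_1j)|\ge\ep N$, then some integer $1\le r\le\ep^{-A}$ satisfies
\begin{equation}\label{eq:weyl}
\|ra_2\|_\T\le\ep^{-A}N^{-2},\qquad \|ra_1\|_\T\le\ep^{-A}N^{-1}.
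\end{equation}

\begin{lem}\label{lem:det}
Suppose that $\alpha$ or $\beta$ is Diophantine. There is $\sigma>0$ such that, for large $N$ and every interval $\Lambda\subset[-N^{3/2},N^{3/2}]$ of length $N$, we have $\log|Q_\Lambda|\le N^{1-\sigma}$. If also $\dist(1,\spec W_\Lambda)\ge\delta$ with $0<\delta\le1$, then
\[
\log|Q_\Lambda|\ge-N^{1-\sigma}\log(2/\delta).
\]
The same bounds hold for $B_\Lambda$, with $-D_\Lambda$ in place of $W_\Lambda$.
\end{lem}

\begin{proof}
By \eqref{eq:boundary}, $\|W^k-W'^k\|_1\le Ck$. Hence
\[
\Tr W_\Lambda^k=\sum_{n\in\Lambda}W^k(n,n)+O(k)=\sum_{n\in\Lambda}e(-k\vartheta_n)f_k(\beta+2\alpha n)+O(k),
\]
where $f_k(y)$ is the value of $W^k(0,0)$ at $(\theta,\beta)=(0,y)$. We have $|f_k|\le1$ and $|f_k'|\le2\pi\sum_{j<k}\|XW^j\delta_0\|\le Ck^2$. By Parseval and Cauchy--Schwarz,
\[
\sum_\ell|\hat f_k(\ell)|\le Ck^2,\qquad\sum_{|\ell|>N}|\hat f_k(\ell)|\le Ck^2N^{-1/2}.
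\]
Write $\Lambda=b+\{1,\dots,N\}$. The $\ell$-th Fourier mode produces a Weyl sum with $a_2=-k\alpha$ and $a_1=2(\ell-kb)\alpha-k\beta$.

Let $\rho>0$ be small, $k\le N^\rho$ and $|\ell|\le N$. Suppose this sum has modulus at least $N^{1-\rho}$. Take $r$ from \eqref{eq:weyl} and put $m=rk^2\le N^{(A+2)\rho}$. Then $\|m\alpha\|_\T\le N^{-1/4}$, and
\[
\|m\beta\|_\T\le k\|ra_1\|_\T+2|\ell-kb|\,\|ra_2\|_\T\le N^{-1/4}.
\]
For small $\rho$ this contradicts the Diophantine condition. Therefore $|\Tr W_\Lambda^k|\le Ck^2N^{1-\rho}$ for $k\le N^\rho$.

By the Erd\H os--Tur\'an inequality \cite{KN74} with cutoff $N^{\rho/3}$, the eigenphases of $W_\Lambda$ have discrepancy at most $CN^{-\rho/3}$. The function $\max\{\log|1-e(\cdot)|,\log h\}$, $0<h\le1$, has variation $2\log(2/h)$ and mean in $[0,h]$. Koksma's inequality \cite{KN74} gives the upper bound with $h=1/N$ and the lower bound with $h=\delta$, for $\sigma=\rho/4$. Finally, $B_\Lambda$ is the case $T=0$, $E=0$, with $\theta$ replaced by $\theta+\frac12$.
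\end{proof}

\subsection{The mean speed}
Write $\omega=(\theta,\beta)$ and $S\omega=(\theta+\beta+\alpha,\beta+2\alpha)$, so that $\vartheta_{n+1}(\omega)=\vartheta_n(S\omega)$. For irrational $\alpha$, the map $S$ is uniquely ergodic on $\T^2$ \cite{Fur61}. Let $\cM$ be the von Neumann algebra of bounded measurable families of operators with $Y_\omega(n+1,m+1)=Y_{S\omega}(n,m)$. It has the faithful normal tracial state
\[
\tau(Y)=\int_{\T^2}Y_\omega(0,0)\,d\omega .
\]
The velocity averaged over $t$ steps is the self-adjoint element
\[
v_t=\frac{W^{-t}XW^t-X}{t}=\frac1t\sum_{j=0}^{t-1}W^{-j}v_1W^j\in\cM .
\]
Here $v_1=D^{-1}\mathsf vD$, where $\mathsf v$ is the convolution with symbol $\frac1{2\pi}(g(E-\phi))'$. Consequently
\begin{equation}\label{eq:speed}
\tau(v_t)=0,\qquad\tau|v_1|=\frac1{2\pi}\Var_\T\, g(E-\phi).
\end{equation}
Our basic hypothesis is
\begin{equation}\tag{S}\label{S}
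\alpha\text{ is irrational, and }\max_{E\in I}\tau|v_t|<2\text{ for some }t\ge1 .
\end{equation}
For $H$ and irrational $\alpha$, \eqref{eq:var} gives \eqref{S} with $t=1$. For $U$ we have $(\tau|v_t|)^2\le\tau(v_t^2)=\cE_t/t^2$, so \eqref{S} holds for every irrational $\alpha\in\cO_\kappa$.

We use Brown's theorem \cite{Bro86}; see also \cite[Section 2]{HS07}. To each $Y\in\cM$ it assigns a compactly supported probability measure $\mu_Y$ on $\mathbb C$ such that $\mu_{Y^t}$ is the image of $\mu_Y$ under $z\mapsto z^t$, and
\begin{equation}\label{eq:brown}
\tau\log|1-wY|=\int\log|1-wz|\,d\mu_Y\quad(w\in\mathbb C),\qquad
\int\log^+|z|\,d\mu_Y\le\tau\log^+|Y| .
\end{equation}
For $|\eta|\le\eta_0$, define $W^{(\eta)}\in\cM$ by $W^{(\eta)}(n,m)=e^{\eta(n-m)}W(n,m)$.

\begin{lem}\label{lem:FK}
Assume \eqref{S}. There are $0<\gamma<\eta\le\eta_0$ such that, for all $E\in I$,
\[
\tau\log|1-W|=0,\qquad\tau\log|1-W^{(\pm\eta)}|\le\eta-\gamma .
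\]
\end{lem}

\begin{proof}
Let $Y=W^{(\eta)}$ with $|\eta|\le\eta_0$. Replacing $\theta$ by $\theta-s$ multiplies $Y$ by $e(s)$ and preserves $\tau$. So $\tau\log|1-e(s)Y|$ does not depend on $s$. Averaging over $s$ and using \eqref{eq:brown}, we get
\[
\tau\log|1-Y|=\int\log^+|z|\,d\mu_Y\le\frac1t\,\tau\log^+|Y^t| .
\]
For $\eta=0$, both sides vanish.

Now fix $t$ as in \eqref{S}. By Lemma \ref{lem:local}, $Y^t=W^t(1+\eta tv_t)+O(\eta^2)$ in norm, uniformly in $E$. Thus $\log|Y^t|=\eta tv_t+O(\eta^2)$. The trace of the positive part is $1$-Lipschitz in norm, and $\tau(v_t)=0$. Hence
\[
\frac1t\,\tau\log^+|Y^t|=\frac{|\eta|}2\,\tau|v_t|+O(\eta^2).
\]
The lemma follows on taking $|\eta|$ small.
\end{proof}

\subsection{The cofactors}
The next bound holds at every phase, much like the uniform upper bounds for cocycles in \cite{Fur97}.

\begin{prop}\label{prop:cof}
Assume \eqref{S}. For intervals $\Lambda$ of length $N$ and $x,y\in\Lambda$,
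\[
|\adj(1-W_\Lambda)(x,y)|\le e^{-\gamma|x-y|+o(N)} .
\]
\end{prop}

\begin{proof}
Let $x\ge y$; for $x<y$, exchange their roles in $f$ below and use $-\eta$. Put
\[
f(n)=\min\{\max\{n,y\},x\},\qquad Y=1-e^{\eta f}W_\Lambda e^{-\eta f}.
\]
Then $\adj(1-W_\Lambda)(x,y)=e^{-\eta(x-y)}\adj Y(x,y)$. The norm of $\adj Y$ is the product of the $N-1$ largest singular values of $Y$. So, for any $h>0$,
\begin{equation}\label{eq:reg}
\log\|\adj Y\|\le\log\frac1h+\Tr\ell_h(Y^*Y),\qquad\ell_h(s)=\tfrac12\log(s+h^2).
\end{equation}

Fix $\ep>0$. The quantities $\tau\ell_h(|1-W|^2)$ and $\tau\ell_h(|1-W^{(\eta)}|^2)$ are continuous in $E$. As $h\downarrow0$ they decrease to those of Lemma \ref{lem:FK}. By compactness of $I$, we can fix $h$ so that they are at most $\ep$ and $\eta-\gamma+\ep$, respectively, on $I$. All operators involved are uniformly bounded, so we can also fix a polynomial $P$ within $\ep$ of $\ell_h$ on an interval containing the relevant spectra.

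By Lemma \ref{lem:local}, the entries of $Y$ decay exponentially off the diagonal, uniformly. Away from $x$, $y$ and the endpoints of $\Lambda$, they approach the entries of $1-W^{(\eta)}$ inside $[y,x]$, and those of $1-W$ outside. So the diagonal entries of $P(Y^*Y)$ approach the corresponding infinite-volume entries as the distance to these four points grows, uniformly. Therefore
\[
\Tr P(Y^*Y)=\sum_{n\in[y,x]}P(|1-W^{(\eta)}|^2)(n,n)+\sum_{n\in\Lambda\setminus[y,x]}P(|1-W|^2)(n,n)+o(N).
\]
These are Birkhoff sums over $S$, along at most three intervals, of functions continuous in $(\omega,E)$. By unique ergodicity, we may replace each summand by its mean, with a total error $o(N)$. This gives
\[
\Tr\ell_h(Y^*Y)\le(\eta-\gamma)(x-y)+3\ep N+o(N).
\]
Insert this in \eqref{eq:reg}. Since $\ep$ is arbitrary, the proposition follows.
\end{proof}

\section{Green function decay}\label{sec:green}

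An interval $\Lambda$ of length $N$ is \emph{resonant} at $E$ if $\dist(1,\spec W_\Lambda)<\delta_N^*$.

\begin{prop}\label{prop:green}
Assume \eqref{S}, and let $\alpha$ or $\beta$ be Diophantine. Let $\Lambda\subset[-N^{3/2},N^{3/2}]$ be an interval of length $N$ which is not resonant at $E$. Then $|G_\Lambda(x,y)|\le e^{-\gamma|x-y|+o(N)}$. Every polynomially bounded solution of $W\psi=\psi$ satisfies
\begin{equation}\label{eq:poisson}
|\psi(x)|\le e^{-\gamma d(x)+o(N)}\sum_{m\in\Z}e^{-\eta_0d(m)}|\psi(m)|,\qquad x\in\Lambda .
\end{equation}
\end{prop}

\begin{proof}
Lemma \ref{lem:det} gives $|Q_\Lambda|\ge e^{-o(N)}$, so the first claim follows from Proposition \ref{prop:cof} and Cramer's rule. Next, $\psi|_\Lambda=G_\Lambda\big[((W-W')\psi)|_\Lambda\big]$. Apply \eqref{eq:boundary}, and use $\gamma\le\eta_0$ and $|x-n|+d(n)\ge d(x)$.
\end{proof}

\section{From spectral separation to localization}\label{sec:loc}

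\subsection{Excluding double resonances}
Fix $\theta$ and one of $\alpha,\beta$, and call the other $s\in[0,1]$. Then $\partial_s\vartheta_n=n^\nu$ with $\nu\in\{1,2\}$. For $x\in\Z$ and $0<\ep<\frac12$, put
\[
\Lambda_0(x)=\{n:|n|\le\ep^2|x|\},\qquad\Lambda_1(x)=\{n:|n-x|\le(1-\ep)|x|\}.
\]

\begin{lem}\label{lem:double}
There is $\ep_0=\ep_0(\phi,I)>0$ with the following property. For each $\ep<\ep_0$, all $s$ outside a set of Hausdorff dimension zero, and all large $|x|$, there is no $E\in I$ at which $\Lambda_0(x)$ and $\Lambda_1(x)$ are both resonant.
\end{lem}

\begin{proof}
On the rectangle $I\times[0,1]$, write the eigenvalues of $W_{\Lambda_0}$ as $e(\xi_j(E,s))$, with continuous real functions $\xi_1\le\xi_2\le\dots\le\xi_1+1$. Write those of $W_{\Lambda_1}$ as $e(\zeta_k(E,s))$ in the same way. By Rellich's theorem, these functions are piecewise analytic in each variable. We have
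\[
\partial_EW_\Lambda=ig'(E-T_\Lambda)W_\Lambda,\qquad\partial_sW_\Lambda=-2\pi iW_\Lambda X^\nu .
\]
The Feynman--Hellmann formula therefore gives constants $0<c_1\le c_2$, depending only on $\phi$ and $I$, with
\[
c_1\le\partial_E\xi_j,\ \partial_E\zeta_k\le c_2,\qquad|\partial_s\xi_j|\le\ep M,\qquad|\partial_s\zeta_k|\ge M,\qquad M=(\ep|x|)^\nu.
\]
Also $\partial_s\zeta_k$ has constant sign. Take $\ep_0=c_1/(2c_2)$, and let $\delta$ be the larger of the two resonance thresholds.

At a double resonance, $|\xi_j-l|<\delta$ and $|\zeta_k-m|<\delta$ for some $j,k$ and integers $l,m$. There are $O(|x|^6)$ possible quadruples $(j,k,l,m)$. If $(E,s)$ and $(E',s')$ have the same quadruple, then
\[
c_1|E-E'|\le2\delta+\ep M|s-s'|,\qquad M|s-s'|\le2\delta+c_2|E-E'| .
\]
Hence $|s-s'|\le C\delta$. So the bad $s$ for a given $x$ are covered by $O(|x|^6)$ intervals of length $C\delta$. Since $\delta$ decays faster than any power of $|x|$, we have $\sum_x|x|^6\delta^h<\infty$ for every $h>0$. The set of $s$ which are bad for infinitely many $x$ therefore has dimension zero.
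\end{proof}

\subsection{Proof of Theorem \ref{thm:H}(i), (ii) and Theorem \ref{thm:U}(i)}
Remove the sets of Lemma \ref{lem:double} for all $I=[-j,j]$, $j\in\mathbb N$, and all rational $\ep<\ep_0$. Remove also the non-Diophantine $s$. For $H$, remove in addition those $s$ for which some $\vartheta_n\equiv\frac12$, or for which
\begin{equation}\label{eq:poles}
\|\vartheta_n-\tfrac12\|_\T<\delta^*_{|n|}\qquad\text{for infinitely many }n .
\end{equation}
For each $n\neq0$, the inequality in \eqref{eq:poles} confines $s$ to $O(n^2)$ intervals of length at most $2\delta^*_{|n|}$. So everything removed has dimension zero. For the remaining parameters in the two theorems, Proposition \ref{prop:green} applies.

Fix $I$ and $\ep$. Let $u\ne0$ be a polynomially bounded solution of $Hu=Eu$, or of $Uu=e^{-iE}u$, with $E\in I$. Put
\[
\|u\|_x=\sum_me^{-\eta_0(|m|-2|x|)_+}|u(m)| .
\]
In the case of $H$, the sequence $\psi$ of Lemma \ref{lem:cayley} satisfies $|u(n)|\le2|\psi(n)|$ and $\|\psi\|_x\le C\|u\|_x$. For large $|x|$, one of $\Lambda_0(x)$, $\Lambda_1(x)$ is not resonant, and both lie in $[-2|x|,2|x|]$. Thus \eqref{eq:poisson} gives
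\begin{equation}\label{eq:alt}
\min\{|u(x)|,|u(y)|\}\le e^{-c|x|}\|u\|_x\qquad\text{for }|x|\ge x_0,\ |y|\le\tfrac12\ep^2|x|,
\end{equation}
with $c>0$ and $x_0$ independent of $E$ and $u$. Choose $y$ with $u(y)\ne0$. Since $\|u\|_x$ grows polynomially, $u$ decays exponentially.

By Schnol's lemma, such a solution exists at spectrally almost every $E$. (If $\mu_{nm}$ are the spectral measures and $\mu=\sum_n(1+n^2)^{-1}\mu_{nn}$, one may take $u(n)=d\mu_{nm}/d\mu$ for a suitable $m$.) So the spectrum is pure point. For an orthonormal eigenbasis, \eqref{eq:alt} and Cauchy--Schwarz give
\[
\sum_{E_j\in I}|u_j(x)u_j(y)|\le e^{-c|x|}\sum_j\|u_j\|_x\big(|u_j(x)|+|u_j(y)|\big)\le C|x|e^{-c|x|}.
\]
This proves \eqref{eq:loc}. \qed

\subsection{Proof of Theorem \ref{thm:H}(iii)}
Let $\rho+\rho^{-1}=(E+i)/\lambda$ with $|\rho|>1$, so that $|\rho|=e^{L(E)}$. If $\Lambda$ has length $N$, the three-term recurrence gives, as in \cite{SW26},
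\[
|A_\Lambda|=|\lambda|^N\left|\frac{\rho^{N+1}-\rho^{-N-1}}{\rho-\rho^{-1}}\right|=|\lambda|^Ne^{L(E)N+O(1)} .
\]
Let $u$ be an eigenfunction. For large $|x|$, the interval $\Lambda_0(x)$ is resonant, since otherwise \eqref{eq:poisson} would force $u=0$. So $\Lambda_1(x)=[a,b]$ is not resonant. Cramer's rule, \eqref{eq:factor} and Lemma \ref{lem:det} give
\[
|(H_{[a,b]}-E)^{-1}(x,b)|=|\lambda|^{b-x}\frac{|A_{[a,x-1]}Q_{[a,x-1]}B_{[x,b]}|}{|A_{[a,b]}Q_{[a,b]}|}\le e^{-L(E)(b-x)+o(|x|)},
\]
and likewise at $a$. The Poisson formula yields $|u(x)|\le e^{-(1-\ep)L(E)|x|+o(|x|)}$, and $\ep$ is arbitrarily small.

For the lower bound, consider the transfer matrix from $0$ to $n$. It has determinant $1$, and its entries are $\pm\lambda^{-\#J}\det(H_J-E)$ for intervals $J$ within distance $O(1)$ of the one joining $0$ and $n$. Since \eqref{eq:poles} is excluded, Lemma \ref{lem:det} gives $|B_J|\ge e^{-o(|n|)}$ and $|Q_J|\le e^{o(|n|)}$. By \eqref{eq:factor}, the transfer matrix and its inverse have norm at most $e^{L(E)|n|+o(|n|)}$. This gives the matching lower bound. \qed

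\subsection{Proof of Theorem \ref{thm:U}(ii)}
Here $\mathsf v$ has symbol $\kappa\sin2\pi x$ and commutes with $T$. Hence $2Uv_2U^{-1}=\mathsf v+D^{-1}\mathsf vD$. Integration in $\beta$ gives
\[
\tau(\mathsf vD^{-1}\mathsf vD)=\sum_m|\mathsf v(0,m)|^2\int_0^1e(\beta m+\alpha m^2)\,d\beta=|\mathsf v(0,0)|^2=0 .
\]
So $\cE_2=4\tau(v_2^2)=2\tau(\mathsf v^2)=\kappa^2$. This is less than $16$ when $|\kappa|<4$. \qed

\section{Large kicks}\label{sec:large}

\subsection{One cut controls the speed}
Let $\chi_m$ be the projection onto $\ell^2([m,\infty))$. A \emph{cut} is an operator $\Pi$ such that $\Pi-\chi_1$ has finitely many nonzero entries. For a fixed cut, the quantity
\[
\|U^{-1}\Pi U-\Pi\|_1=\|e^{iT}\Pi e^{-iT}-D\Pi D^{-1}\|_1
\]
is finite, independent of $\theta$, and continuous in $(\alpha,\beta)$.

\begin{lem}\label{lem:cut}
Let $\alpha$ be irrational. If $|\kappa|\,\|U^{-1}\Pi U-\Pi\|_1<4$ for some $\beta$ and some cut $\Pi$, then $\alpha\in\cO_\kappa$.
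\end{lem}

\begin{proof}
By the mean ergodic theorem, $v_t$ converges in $L^2(\cM,\tau)$ to some $\bar v$. This limit commutes with $U$, has norm at most $|\kappa|$, and satisfies
\[
\tau(\bar vv_1)=\tau(\bar v^2)=\lim_{t\to\infty}\cE_t/t^2 .
\]
Consider the current $J(\omega)=\Tr\big(\bar v(U^{-1}\Pi U-\Pi)\big)$. It does not depend on the cut, because $\Tr(\bar v(U^{-1}RU-R))=0$ for every finite matrix $R$. Comparing the cuts $\chi_1$ and $\chi_2$ gives $J\circ S=J$. So $J$ is almost everywhere constant.

Put $j_m=U^{-1}\chi_mU-\chi_m$. Then $\sum_mj_m\delta_0=v_1\delta_0$, with exponentially decaying terms. By covariance,
\[
\int J\,d\omega=\sum_n\int(\bar vj_1)(n,n)\,d\omega=\sum_n\int(\bar vj_{1-n})(0,0)\,d\omega=\tau(\bar vv_1).
\]
Thus $\lim\cE_t/t^2\le|\kappa|\,\|U^{-1}\Pi U-\Pi\|_1$ for almost every $\beta$. By continuity, this holds for every $\beta$.
\end{proof}

\subsection{Cuts at rational frequencies}
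Let $\alpha=p/q$ in lowest terms, with $q$ odd. Take $\theta=0$ and write $U_\beta$ for $U$. The operator $U_0$ is $q$-periodic. Its action on sequences with $\psi(n+q)=e(k)\psi(n)$ is given by a unitary $q\times q$ matrix $U_0(k)$, which is analytic and $1$-periodic in $k$. These are the Bloch matrices of the resonant rotor studied in \cite{Gua09}.

\begin{lem}\label{lem:simple}
The set of $\kappa\ne0$ for which $U_0(0)$ has a multiple eigenvalue is countable and contains no algebraic number.
\end{lem}

The proof is in Appendix \ref{app}.

\begin{lem}\label{lem:barrier}
If $U_0(0)$ has simple spectrum, then for every $\ep>0$ there are $\beta$ and a cut $\Pi$ with $\|U_\beta^{-1}\Pi U_\beta-\Pi\|_1<\ep$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the algebra of $q$-periodic operators whose entries decay exponentially off the diagonal. For $Y\in\mathcal A$ put
\[
\|Y\|_2^2=\frac1q\sum_{n=1}^q\|Y\delta_n\|^2=\frac1q\int_0^1\|Y(k)\|_{\rm HS}^2\,dk .
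\]

\emph{Step 1: $U_0$ has a logarithm in $\mathcal A$.} By Rellich's theorem, $U_0(k)=\sum_{a=1}^qe^{-i\xi_a(k)}P_a(k)$, with real functions $\xi_a$ and rank one projections $P_a$ which are analytic on $\R$. The reflection $n\mapsto-n$ commutes with $U_0$. So the spectrum of $U_0(k)$ is even in $k$ about $0$ and about $1$, and it is simple at both points. Each $\xi_a$ is therefore even about both points, and hence $2$-periodic. Normalize its mean to lie in $[0,2\pi)$. Then the shift $k\mapsto k+1$ permutes the pairs $(\xi_a,P_a)$. So $\sum_a\xi_aP_a$ is analytic and $1$-periodic. It defines a self-adjoint $\Xi\in\mathcal A$ with $U_0=e^{-i\Xi}$.

\emph{Step 2: for small $\beta$, the velocity is almost a coboundary.} We have $U_\beta=U_0e(-\beta X)$. The map $\Phi_\beta(Y)=U_\beta^{-1}YU_\beta$ preserves $\mathcal A$, and $\Phi_\beta(Y)\to\Phi_0(Y)$ in norm as $\beta\to0$. Let $v=U_\beta^{-1}XU_\beta-X\in\mathcal A$ and $\Xi'=i[X,\Xi]$. Since $\Phi_\beta(\Xi)=e(\beta X)\Xi e(-\beta X)$, we have, in norm as $\beta\to0$,
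\[
Z_\beta:=v+\frac{\Phi_\beta(\Xi)-\Xi}{2\pi\beta}\ \longrightarrow\ Z_0:=-\int_0^1e^{is\Xi}\,\Xi'e^{-is\Xi}\,ds+\Xi' .
\]
In each fiber, $P_aZ_0P_a=0$ for all $a$. Moreover, $U_0(k)$ has simple spectrum for almost every $k$. Hence $\|\frac1t\sum_{j<t}\Phi_0^j(Z_0)\|_2\to0$ as $t\to\infty$. Fix $t$ large and then $\beta\ne0$ small, so that
\[
Z=\frac1t\sum_{j=0}^{t-1}\Phi_\beta^j(Z_\beta)\quad\text{satisfies}\quad\|Z\|_2<\frac\ep2 .
\]
By telescoping, $Z=v+\Phi_\beta(Y)-Y$ for some $Y\in\mathcal A$.

\emph{Step 3: the cut.} Let $N$ be a multiple of $q$, let $P$ project onto $\Lambda=[1,N]$, and put
\[
\Pi=\frac1N\big(f(X)+PYP\big),\qquad f(n)=\min\{\max\{n,0\},N\}.
\]
The entries of $[f(X),U_\beta]-P[X,U_\beta]P$ and of $[P,U_\beta^{\pm1}]$ are $O(e^{-c(d(n)+d(m))})$. So these operators have trace norm $O(1)$ as $N\to\infty$. It follows that
\[
\|N(U_\beta^{-1}\Pi U_\beta-\Pi)-PZP\|_1=O(1).
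\]
Finally, $\|PZP\|_1\le\sqrt N\,\|ZP\|_{\rm HS}=N\|Z\|_2$. Take $N$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:U}(iii)}
Suppose that $U_0(0)$ has simple spectrum at $p/q$. Lemma \ref{lem:barrier} gives $\beta$ and $\Pi$ with $|\kappa|\,\|U^{-1}\Pi U-\Pi\|_1<4$ at $\alpha=p/q$. By continuity, this inequality persists for nearby $\alpha$. By Lemma \ref{lem:cut}, all irrational $\alpha$ near $p/q$ lie in $\cO_\kappa$.

For $q=1$ the spectrum is trivially simple, so $\cO_\kappa\ne\emptyset$ for every $\kappa$. If $\kappa\ne0$ avoids the sets of Lemma \ref{lem:simple} for all $p/q$, then the closure of $\cO_\kappa$ contains every rational with odd denominator. The case $\kappa=0$ is covered by (ii). \qed

\appendix
\section{Auxiliary estimates}\label{app}

\subsection{Proof of Lemma \ref{lem:local}}
This is the argument of Combes and Thomas \cite{CT73}. Choose $\eta_0>0$ with $\sum_n|\hat\phi(n)|(e^{2\eta_0|n|}-1)\le\frac14$. For any $\Lambda\subset\Z$ and any bounded $1$-Lipschitz function $f$, the Schur test gives
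\[
\|e^{2\eta_0f}T_\Lambda e^{-2\eta_0f}-T_\Lambda\|\le\tfrac14 .
\]
So if $z$ is at distance $\frac12$ from $[-\|T\|,\|T\|]$, the Neumann series gives $|(z-T_\Lambda)^{-1}(n,m)|\le4e^{-2\eta_0|n-m|}$. The function $e^{ig}$ is holomorphic in the strip $|\operatorname{Im}y|<1$, and Cauchy's formula along this contour proves the first claim.

Let $T'=T_\Lambda\oplus T_{\Z\setminus\Lambda}$. If $(T-T')(a,b)\ne0$, then an endpoint of $\Lambda$ lies between $a$ and $b$. So this entry is $O(e^{-2\eta_0(d(a)+d(b))})$. The resolvent identity and the same contour integral give \eqref{eq:boundary}. \qed

\subsection{Proof of Lemma \ref{lem:simple}}
Use the Fourier basis of $\ell^2(\Z/q\Z)$. Completing the square in a Gauss sum gives
\[
U_0(0)_{jl}=d_j\,\mathfrak g\,\zeta^{(j-l)^2},\qquad d_j=e^{-i\kappa\cos(2\pi j/q)},
\]
where $\mathfrak g\ne0$ is algebraic and $\zeta$ is a primitive $q$-th root of unity. So the discriminant of the characteristic polynomial has the form $\sum_ma_me^{-i\kappa b_m}$, with algebraic $a_m$ and distinct algebraic $b_m$. Suppose it is not identically zero. Then its zeros are isolated, and by the Lindemann--Weierstrass theorem it has no nonzero algebraic zero. It therefore suffices to find one complex $\kappa$ for which the spectrum is simple.

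The matrix preserves even and odd vectors. Write $\zeta^{-2}=e^{i\varphi}$. Apart from the row factors $d_j$, the two blocks are
\[
\mathfrak g\,\zeta^{j^2+l^2}\,2\cos(jl\varphi)\quad(0\le j,l\le\tfrac{q-1}2),\qquad
\mathfrak g\,\zeta^{j^2+l^2}\,2i\sin(jl\varphi)\quad(1\le j,l\le\tfrac{q-1}2),
\]
with the column $l=0$ of the first block halved. The numbers $y_j=2\cos j\varphi$ are distinct, and $\sin j\varphi\ne0$ for $j\ge1$. For $l\ge1$, the quantities $2\cos(jl\varphi)$ and $\sin(jl\varphi)/\sin(j\varphi)$ are monic polynomials in $y_j$ of degrees $l$ and $l-1$. So the leading principal minors of both blocks are nonzero multiples of Vandermonde determinants. The ratio of the minor ending at index $r$ to the preceding one is, respectively,
\[
\pi_r^+=\mathfrak g\,\zeta^{2r^2}\prod_{0\le m<r}(y_r-y_m),\qquad
\pi_r^-=\mathfrak g\,\zeta^{2r^2}\,2i\sin(r\varphi)\prod_{1\le m<r}(y_r-y_m).
\]
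For $r\ge1$ the quotient $\pi_r^+/\pi_r^-$ is purely imaginary, so $\pi_r^+\ne\pi_r^-$.

Now let $\kappa=iR$ with $R\to+\infty$. Then $d_{j+1}/d_j\to0$ for $0\le j<\frac{q-1}2$. In each block, every coefficient of the characteristic polynomial is a sum of principal minors, and the leading minor dominates. By Rouch\'e's theorem, the eigenvalues are $d_r\pi_r^\pm(1+o(1))$. These are distinct for large $R$. \qed

\begin{thebibliography}{CCIF79}
\bibitem[BGS01]{BGS01} J. Bourgain, M. Goldstein and W. Schlag, Anderson localization for Schr\"odinger operators on $\Z$ with potentials given by the skew-shift, \emph{Comm. Math. Phys.} 220 (2001).
\bibitem[BJ02]{BJ02} J. Bourgain and S. Jitomirskaya, Absolutely continuous spectrum for 1D quasiperiodic operators, \emph{Invent. Math.} 148 (2002).
\bibitem[Bou02]{Bou02} J. Bourgain, Estimates on Green's functions, localization and the quantum kicked rotor model, \emph{Ann. of Math.} 156 (2002).
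\bibitem[Bro86]{Bro86} L. G. Brown, Lidskii's theorem in the type II case, in \emph{Geometric methods in operator algebras (Kyoto, 1983)}, Longman, 1986.
\bibitem[Cao26]{Cao26} H. Cao, Arithmetic localization for quasiperiodic long-range operators with monotone potentials, arXiv:2610.39448.
\bibitem[CCIF79]{CCIF79} G. Casati, B. V. Chirikov, F. M. Izrailev and J. Ford, Stochastic behavior of a quantum pendulum under a periodic perturbation, \emph{Lecture Notes in Phys.} 93 (1979).
\bibitem[CG84]{CG84} G. Casati and I. Guarneri, Non-recurrent behaviour in quantum dynamics, \emph{Comm. Math. Phys.} 95 (1984).
\bibitem[CT73]{CT73} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973).
\bibitem[CW21]{CW21} C. Cedzich and A. H. Werner, Anderson localization for electric quantum walks and skew-shift CMV matrices, \emph{Comm. Math. Phys.} 387 (2021).
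\bibitem[FGP82]{FGP82} S. Fishman, D. R. Grempel and R. E. Prange, Chaos, quantum recurrences, and Anderson localization, \emph{Phys. Rev. Lett.} 49 (1982).
\bibitem[Fur61]{Fur61} H. Furstenberg, Strict ergodicity and transformation of the torus, \emph{Amer. J. Math.} 83 (1961).
\bibitem[Fur97]{Fur97} A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).
\bibitem[GT12]{GT12} B. Green and T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012).
\bibitem[Gua09]{Gua09} I. Guarneri, On the spectrum of the resonant quantum kicked rotor, arXiv:0902.3896.
\bibitem[Her83]{Her83} M. Herman, Une m\'ethode pour minorer les exposants de Lyapounov\dots, \emph{Comment. Math. Helv.} 58 (1983).
\bibitem[HN96]{HN96} N. Hatano and D. R. Nelson, Localization transitions in non-Hermitian quantum mechanics, \emph{Phys. Rev. Lett.} 77 (1996).
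\bibitem[HS07]{HS07} U. Haagerup and H. Schultz, Brown measures of unbounded operators affiliated with a finite von Neumann algebra, \emph{Math. Scand.} 100 (2007).
\bibitem[KN74]{KN74} L. Kuipers and H. Niederreiter, \emph{Uniform distribution of sequences}, Wiley, 1974.
\bibitem[Kr\"u11]{Kru11} H. Kr\"uger, Orthogonal polynomials on the unit circle with Verblunsky coefficients defined by the skew-shift, arXiv:1111.4019.
\bibitem[Sim85]{Sim85} B. Simon, Almost periodic Schr\"odinger operators IV. The Maryland model, \emph{Ann. Physics} 159 (1985).
\bibitem[SS89]{SS89} B. Simon and T. Spencer, Trace class perturbations and the absence of absolutely continuous spectra, \emph{Comm. Math. Phys.} 125 (1989).
\bibitem[SW26]{SW26} Y. Shi and L. Wen, All coupling Anderson localization in the quantum kicked rotor model, arXiv:2611.18320.
\bibitem[SY19]{SY19} J. Shi and X. Yuan, Anderson localization for the quantum kicked rotor model, arXiv:1909.13763.
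\bibitem[SY21]{SY21} J. Shi and X. Yuan, Anderson localization for a generalized Maryland model with potentials given by skew shifts, \emph{J. Spectr. Theory} 11 (2021).
\bibitem[Voi79]{Voi79} D. Voiculescu, Some results on norm-ideal perturbations of Hilbert space operators, \emph{J. Operator Theory} 2 (1979).
\end{thebibliography}

\end{document}
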